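\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{lemm}{Lemma}
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\newenvironment{proof}{\noindent{\em Proof:}}{\hspace*{5mm}$\Box$\bigskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RM}{\mathcal{RM}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wl}{\mathrm{w}_L}
\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_2}

\begin{document}

\title{$\Z_4$-linear Reed-Muller codes achieve capacity\\ and outperform the binary linear ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $\Z_4$-linear Reed-Muller codes $\RM_s(r,m)$ of Pujol, Rif\`a and Solov'eva are shown to achieve the capacity of every binary memoryless symmetric channel. Their block error probability under maximum likelihood decoding is determined up to a factor $1+o(1)$ at every positive rate below capacity, and so is that of the binary linear code $RM(r,m)$. For $s=0$ the two probabilities are asymptotically equal. For $s\geq1$ the $\Z_4$-linear code is better by an unbounded factor, which for $s\geq 3$ is asymptotically half the length. The comparison comes from an asymptotic count of the codewords of minimum weight in each family. Reed-Muller codes over $\Z_{2^k}$ are also shown to achieve the group capacity of every $\Z_{2^k}$-symmetric channel.
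\end{abstract}

\section{Introduction}

Hammons, Kumar, Calderbank, Sloane and Sol\'e \cite{Ham} described the Kerdock codes, and variants of the Preparata and Goethals codes, as Gray images of linear codes over $\Z_4$. The Reed-Muller code $RM(r,m)$ has no such description for $3\leq r\leq m-2$ \cite{Hou}. Solov'eva \cite{Sol}, and then Pujol, Rif\`a and Solov'eva \cite{PRS}, constructed substitutes. These are the quaternary linear codes $\RM_s(r,m)$, $0\leq s\leq\lfloor\frac{m-1}{2}\rfloor$, whose Gray images have the length $n=2^m$, the size and the minimum distance $d=2^{m-r}$ of $RM(r,m)$. Their weight distribution was left as a question in \cite{PRS}.

Since then the binary linear codes have been found to achieve Shannon capacity. This was proved for erasures by Kudekar et al.\ \cite{Kud}, and for all binary memoryless symmetric (BMS) channels by Reeves and Pfister \cite{RP} (bit error) and by Abbe and Sandon \cite{AS} (block error). Recently Pfister \cite{Pf} obtained a block error bound of the form $\exp(-2^{c\sqrt m})$. Much sharper results on the gap to capacity are known for erasures \cite{HKMU}. These proofs use linearity and the affine group, so equality of parameters does not carry them over to other codes. The extensions to larger fields assume more channel symmetry than an additive one, see \cite[Appendix C]{Pf}.

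One would like to know whether the $\Z_4$-linear codes correct random errors as well as the codes they imitate. We prove that they do, and that all the families but one do better. Let $W$ be a BMS channel of capacity $I(W)<1$, and let the rate tend to a limit in $(0,I(W))$. We show that the block error probabilities under maximum likelihood decoding satisfy
$$
P_e(RM(r,m))\sim 2^r\gauss{m}{r}\pi_d,\qquad P_e(\RM_s(r,m))\sim\theta_s\,P_e(RM(r,m)),
$$
where $\pi_d=\exp(-n^{1/2+o(1)})$ is the error probability of the repetition code of length $d$, and
\begin{equation}\label{eq:theta}
\theta_0=1,\qquad \theta_1=\frac1d+\frac dn,\qquad
\theta_2=\frac1{d^2}+\frac{d^2}{n^2}+\frac{10}{n},\qquad
\theta_s=\frac2n\quad(s\geq3).
\end{equation}

Section~\ref{sec:2} describes the codes by polynomials. Section~\ref{sec:3} proves the capacity theorem, over every ring $\Z_{2^k}$, by adapting the method of \cite{Pf}. Section~\ref{sec:4} shows that, up to capacity, only the lightest codewords contribute to the error probability. Section~\ref{sec:5} counts these codewords and ends with the main result, Theorem~\ref{theo:main}. Section~\ref{sec:6} contains conclusions and open questions.

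\section{Quaternary codes and channels}\label{sec:2}

\subsection{Symmetric channels}

Let $q=2^k$. A memoryless channel with inputs in $\Z_q$ is {\it $\Z_q$-symmetric} if its output for the input $x$ is distributed as $\sigma^x\zeta$, where $\zeta$ is the output for the input $0$ and $\sigma$ is a transformation of the output space with $\sigma^q=1$. The BMS channels are the case $q=2$. We write $P_e$ for the block error probability of maximum likelihood decoding with ties broken uniformly. For a subgroup of $\Z_q^N$ it does not depend on the transmitted word, and it cannot increase on passing to a smaller subgroup. Information is measured in bits.

The Gray map sends $0,1,2,3$ to $00,01,11,10$ and turns the Lee weight $\wl$ into the Hamming weight. Adding $1$ in $\Z_4$ corresponds to $(b_1,b_2)\mapsto(b_2,b_1+1)$. Hence two uses of a BMS channel form a $\Z_4$-symmetric channel. A quaternary code is always sent through a BMS channel in this way.

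Put $R(r,m)=2^{-m}\sum_{i\leq r}\binom mi$. Changing $r$ or $m$ by one changes $R(r,m)$ by $O(m^{-1/2})$. If $R(r,m)$ tends to a limit in $(0,1)$, then $r=m/2+O(\sqrt m)$.

\subsection{Polynomial codes}

A vector of length $2^\mu$ over $\Z_q$ is a function on $\{0,1\}^\mu$, and it has a unique expression as a $\Z_q$-combination of monomials $x_S=\prod_{i\in S}x_i$. Let $\cP(r,\mu)$, or briefly $\cP(r)$, be the set of functions of degree at most $r$. Define
$$
\cN_q(r,\mu)=\sum_{j=0}^{k-1}2^{k-1-j}\,\cP(r-j,\mu).
$$
Thus $\cN_2(r,\mu)=RM(r,\mu)$ and $\cN_4(r,\mu)=\cP(r-1)+2\cP(r)$. These functions are nonclassical polynomials in the sense of Tao and Ziegler \cite{TZ}. We identify $\{0,1\}^\mu$ with $\Z_2^\mu$ and call its affine subspaces {\it flats}.

\begin{lemm}\label{lemm:affine}
If $L:\Z_2^\nu\to\Z_2^\mu$ is affine, then $f\mapsto f\circ L$ maps $\cN_q(r,\mu)$ into $\cN_q(r,\nu)$. It is onto when $L$ is injective.
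\end{lemm}

\begin{proof}
The code $\cN_q(r,\mu)$ is spanned by the terms $2^ex_S$ with $|S|-e\leq r-k+1$. The parity of the variables in $S$, as a function with values $0$ and $1$, is $\sum_{\emptyset\neq T\subset S}(-2)^{|T|-1}x_T$. Substituting such a function, or its complement, for each variable does not increase $|S|-e$. For the last claim use a left inverse of $L$.
\end{proof}

We will use that a nonzero element of $\cP(e)$ is nonzero on a fraction at least $2^{-e}$ of the points. Over $\Z_4$, the two binary digits of an element of $\cP(1)$ are Boolean functions of degrees at most $1$ and $2$. So each of its level sets has an indicator of degree at most $3$ over $\Z_2$.

\subsection{The families $\RM_s(r,m)$}

For a generator matrix $G$, let $G'$ be obtained by replacing twos with ones in the rows of order two, and let $\hat G$ be obtained by deleting those rows. From the matrices $G_r$ of one family, the Plotkin and the BQ-Plotkin constructions of \cite{PRS} give, respectively,
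$$
\begin{pmatrix}G_r&G_r\\0&G_{r-1}\end{pmatrix},\qquad
\begin{pmatrix}G_r&G_r&G_r&G_r\\0&G'_{r-1}&2G'_{r-1}&3G'_{r-1}\\0&0&\hat G_{r-1}&\hat G_{r-1}\\0&0&0&G_{r-2}\end{pmatrix}.
$$
The family $\RM_s(r,m)$ arises from $G_0=(2)$, $G_1=(1)$ by $s$ BQ-Plotkin steps followed by $m-1-2s$ Plotkin steps. A negative order means the zero code, and an order at least $m$ means the whole space. By \cite{PRS}, the code has rate $R(r,m)$ and minimum Lee distance $d=2^{m-r}$.

The $i$-th BQ-Plotkin step introduces a {\it block} of two variables $u_i,v_i$, and each Plotkin step introduces a single variable. Put $\xi_i=u_i+2v_i$. The four patterns $(1,1,1,1)$, $(0,1,2,3)$, $(0,0,1,1)$, $(0,0,0,1)$ are the functions $1,\xi_i,v_i,u_iv_i$. A {\it basic product} is a product $b_1\cdots b_s$, with $b_i\in\{1,\xi_i,v_i,u_iv_i\}$, times a monomial in the single variables. It is of {\it type} $\xi$ or $v$ according to the first $b_i$ of degree one, and {\it neutral} if there is none. The basic products of degree at most $r$ form a basis of $\cP(r)$.

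\begin{prop}\label{prop:poly}
The code $\RM_s(r,m)$ is spanned by $\cP(r-1,m-1)$, the basic products of degree $r$ and type $\xi$, and the doubles of the neutral basic products of degree $r$. In particular,
$$
\RM_0(r,m)=\cN_4(r,m-1),\qquad \RM_s(r,m)\subset\cP(r,m-1)\subset\RM_0(r+1,m).
$$
\end{prop}

\begin{proof}
We prove at the same time that the span of $G'_r$ is obtained by not doubling the neutral products, and that of $\hat G_r$ by omitting them. This holds for $m=1$, for the zero code and for the whole space. In a BQ-Plotkin step, the factors $1$ and $u_iv_i$ preserve types and neutrality. The factors $\xi_i$ and $v_i$ preserve existing types and turn neutral products into products of type $\xi$ and $v$. In degree $r$, the former are supplied by $G'_{r-1}$ and the latter are omitted by $\hat G_{r-1}$. A Plotkin step changes no type.
\end{proof}

\section{Capacity}\label{sec:3}

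For a $\Z_q$-symmetric channel, let $I_j$ be the mutual information when the input is uniform on $2^j\Z_q$, and put
$$
R^*=\min_{0\leq j<k}\frac{I_j}{k-j}.
$$
Define the rate of a subgroup $\mathcal C\subset\Z_q^N$ as $N^{-1}\log_q|\mathcal C|$. Since $|\mathcal C\cap2^j\Z_q^N|\geq|\mathcal C|^{(k-j)/k}$, no sequence of subgroups is reliable at a rate above $R^*$. This is the group capacity, which Como and Fagnani \cite{CF} attained with random codes.

\begin{theo}\label{theo:cap}
Fix a $\Z_q$-symmetric channel and $R<R^*$. The codes $\cN_q(r,\mu)$ of rate at most $R$ have $P_e=o(2^{-\mu})$ as $\mu\to\infty$.
\end{theo}

\begin{proof}
As in \cite{AS,Pf}, we combine weak estimates obtained from subspaces, and as in \cite{Pf} we do so with Finner's inequality. Over a ring such an estimate may see only a quotient of the alphabet, so we decode one binary digit at a time. Enlarging the code if necessary, we assume $r\geq k-1$, so that it contains the constants.

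Put $j=\lceil\mu^{1/3}\rceil$ and $\nu=\mu-j$. The code $\cN_q(r,\nu)$ has rate at most $R+o(1)$. Let $X$ be uniform on it, let $Y$ be the output, and let $Y_*$ be $Y$ without the coordinate at the origin. The chain rule and translation invariance give
$$
kR+o(1)\geq2^{-\nu}I(X;Y)\geq I(X_0;Y_0\mid Y_*)\geq I_0-I(X_0;Y_*).
$$
For a character $\chi$ of $\Z_q$, put $g_\chi(Y_*)=\E[\chi(X_0)\mid Y_*]$. By Jensen's inequality and Parseval's identity,
$$
I(X_0;Y_*)\leq\log_2\Big(1+\sum_{\chi\neq1}\E|g_\chi|^2\Big).
$$
Since $kR<I_0$, some $\chi\neq1$ has $\kappa=\E|g_\chi|^2$ bounded below by a positive constant. Write $g=g_\chi$. For every codeword $c$ we have $g(\sigma^cy)=\chi(c_0)g(y)$. Hence, on the noise vector $\zeta$,
$$
\E g(\zeta)=\E\big[\overline{\chi(X_0)}\,g(Y_*)\big]=\kappa.
$$

Now transmit $f\in\cN_q(r,\mu)$, and let $\bar g(y)$ be the average of $g(y\circ L)$ over all linear injections $L:\Z_2^\nu\to\Z_2^\mu$. By Lemma~\ref{lemm:affine},
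$$
\bar g(\sigma^f\zeta)=\chi(f(0))\,\bar g(\zeta).
$$
Finner's inequality \cite{Fin} says that $\E\prod F_L^{w_L}\leq\prod(\E F_L)^{w_L}$ for nonnegative functions $F_L$ of independent variables, provided that the functions depending on any one variable have total weight at most $1$. A nonzero point lies in the image of a fraction at most $2^{-j}$ of the injections. So we may take equal weights with sum $2^j$.

Let $h$ be one of $\pm\mathrm{Re}(g-\kappa)$, $\pm\mathrm{Im}\,g$, and take $F_L=\exp(\epsilon h(\zeta\circ L))$. Hoeffding's lemma gives $\E F_L\leq e^{\epsilon^2/2}$. By Markov's inequality, the average of $h(\zeta\circ L)$ exceeds $\epsilon$ with probability at most $\exp(-2^j\epsilon^2/2)$. With $\epsilon=\kappa/q$ we obtain
$$
|\bar g(\zeta)-\kappa|\leq\sqrt2\,\kappa/q<\kappa\sin(\pi/q),
$$
except with probability $4\exp(-2^j\epsilon^2/2)$. When this holds, the $q$-th root of unity nearest to $\bar g(\sigma^f\zeta)$ is $\chi(f(0))$. This value determines $f(0)$ modulo $2$, because $\ker\chi\subset2\Z_q$.

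By translation and the union bound, we recover all of $f$ modulo $2$ with error probability $o(2^{-\mu})$. This finishes the case $k=1$. For $k>1$, subtract a codeword with the same residue. What remains is twice a word of $\cN_{q/2}(r,\mu)$, a code of rate at most $R+o(1)$. It is sent through the channel restricted to $2\Z_q$, whose group capacity is at least $R^*$. Induction on $k$ completes the proof.
\end{proof}

For $2^k$-PSK modulation on the Gaussian channel, $kR^*$ is the Shannon capacity of the constellation \cite{CF}, so these explicit codes achieve it. Our main application concerns the codes of \cite{PRS}. It also covers the codes $\mathcal{QRM}(r,\mu)$ of \cite{Ham}, the family containing the quaternary Kerdock and Preparata codes.

\begin{coro}\label{coro:cap}
Let $W$ be a BMS channel and $R<I(W)$. The codes $\RM_s(r,m)$ and $\mathcal{QRM}(r,m-1)$ of rate at most $R$ have $P_e=o(1/n)$, uniformly in $r$ and $s$.
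\end{coro}

\begin{proof}
Two uses of $W$ have $I_0=2I(W)$ and $I_1\geq I(W)$, so $R^*=I(W)$. It suffices to see that both codes lie in $\cN_4(r+1,m-1)$, whose rate is at most $R+o(1)$. For $\RM_s(r,m)$ this is Proposition~\ref{prop:poly}.

The code $\mathcal{QRM}(r,m-1)$ has rate $R(r,m-1)$. It is generated by constants and by traces of multiples of products of at most $r$ conjugates of $\tau(x)$, where $\tau$ is the Teichm\"uller lift to the Galois ring \cite{Ham}. The identity $\tau(a+b)=\tau(a)+\tau(b)+2\tau(\sqrt{ab})$ shows that each conjugate is a linear polynomial plus twice a quadratic one in the binary coordinates of $x$. So the generators lie in $\cP(r)+2\cP(r+1)$.
\end{proof}

\section{The error probability}\label{sec:4}

From now on $W$ is a fixed BMS channel with $0<I(W)<1$, and $R(r,m)$ tends to a limit $R\in(0,I(W))$.

Let $\Lambda$ be the likelihood ratio $W(y|1)/W(y|0)$ when $0$ is sent, and put $Z=\E\Lambda^{1/2}$. Then $0<Z<1$ and $\Lambda$ is not constant. The error probability $\pi_w$ of the repetition code of length $w$ is nonincreasing in $w$. It satisfies $\pi_w\leq Z^w$ and, by Chernoff's theorem, $\pi_w=Z^{w+o(w)}$.

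The first lemma uses the derivative method of Kaufman, Lovett and Porat \cite{KLP}.

\begin{lemm}\label{lemm:count}
Let $r=\mu/2+O(\sqrt\mu)$. Uniformly for $\mu^4\leq w\leq2^{0.96\mu}$, the codes $\cN_4(r,\mu)$ and $RM(r,\mu)$ have $2^{o(w)}$ words of Hamming weight at most $w$.
\end{lemm}

\begin{proof}
Since $2RM(r,\mu)\subset\cN_4(r,\mu)$, it is enough to treat $f\in\cN_4(r,\mu)$. Let $j$ be the largest integer with $2^jw\leq2^\mu/4$. For random linearly independent vectors $a_1,\dots,a_j$, put
$$
\Delta f(x)=\sum_{T\subset\{1,\dots,j\}}(-1)^{|T|}f\Big(x+\sum_{i\in T}a_i\Big).
$$
For every $x$, we have $\Delta f(x)\neq f(x)$ with probability at most $(2^j-1)w/(2^\mu-1)\leq1/4$. A majority vote among $8\mu$ independent choices fails at $x$ with probability at most $e^{-\mu}$. Hence $f$ is the pointwise majority of some $8\mu$ such derivatives.

Change variables so that the $a_i$ are unit vectors. By Lemma~\ref{lemm:affine}, $\Delta f$ is then, up to known signs, a word of $\cP(r-j,\mu-j)$. As $j\geq0.04\mu-3$, Hoeffding's inequality bounds the number of monomials of this code by $2^{\mu-j-c\mu}\leq8w2^{-c\mu}$, for a constant $c>0$. So $f$ is described by $8\mu(\mu^2+16w2^{-c\mu})=o(w)$ bits.
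\end{proof}

The next lemma turns Theorem~\ref{theo:cap} into a much stronger bound on large decoding errors.

\begin{lemm}\label{lemm:local}
Let $D$ be $RM(r,m)$ or the Gray image of $\RM_0(r,m)$. There is an estimator $\tilde x$ such that, for every transmitted $x\in D$,
$$
\Pr\big[d_H(\tilde x,x)>n^{0.95}\big]\leq\exp(-cn^{0.8})
$$
for large $n$, where $c>0$ depends only on $W$ and $R$.
\end{lemm}

\begin{proof}
Quantize the output to obtain a BMS channel $W'$ with finite output alphabet and capacity above $R$. Call its output $Y'$. Replace each symbol of $Y'$ by a uniform symbol, independently with a small probability. The result $Y''$ is the output of a BMS channel whose capacity is still above $R$ and whose transition probabilities are all positive.

Let $X$ be uniform on $D$. Theorem~\ref{theo:cap} and Fano's inequality give $H(X\mid Y'')\leq2$. Fix the transmitted word $x$ and put
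$$
F(y)=-\log_2\Pr[X=x\mid Y''=y].
$$
By symmetry, $\E F(Y'')=H(X\mid Y'')$. Changing one coordinate of $y$ changes $F$ by at most a constant. So McDiarmid's inequality \cite{McD} shows that, except with probability $\exp(-c'n^{0.8})$, the word $x$ belongs to the list
$$
\mathcal L=\{x'\in D:\Pr[X=x'\mid Y'']\geq2^{-n^{0.9}}\}.
$$
This list depends only on $Y''$ and has at most $2^{n^{0.9}}$ words.

Let $\tilde x$ maximize $\Pr[Y'\mid Y'',X=x']$ over $x'\in\mathcal L$, and choose it arbitrarily if $\mathcal L$ is empty. Given $Y''$ and $x$, the coordinates of $Y'$ are independent. The law of $Y'_i$ is proportional to $W'(\cdot\mid x_i)$ times a positive function determined by $Y''_i$. The laws for $x_i=0$ and $x_i=1$ are therefore different, and their Bhattacharyya coefficient is at most some constant $\beta<1$. So a given $x'$ scores at least as well as $x$ with conditional probability at most $\beta^{d_H(x,x')}$. The words of $\mathcal L$ at distance above $n^{0.95}$ contribute at most $2^{n^{0.9}}\beta^{n^{0.95}}$ in total.
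\end{proof}

\begin{theo}\label{theo:union}
Let $C$ be $RM(r,m)$ or the Gray image of $\RM_s(r,m)$, and let $A_w$ be its number of words of weight $w$. For every fixed $\eta>0$, uniformly in $s$,
$$
P_e(C)\sim\sum_{d\leq w\leq(1+\eta)d}A_w\pi_w.
$$
\end{theo}

\begin{proof}
We have $d=n^{1/2+o(1)}$. By Proposition~\ref{prop:poly}, the two lemmas apply to a code containing $C$.

For the upper bound, compute $\tilde x$ and choose a most likely word of $C$ within distance $n^{0.95}$ of it. Maximum likelihood decoding is at least as good, and $C$ is distance invariant. Hence
$$
P_e(C)\leq\exp(-cn^{0.8})+\sum_{d\leq w\leq2n^{0.95}}A_w\pi_w.
$$
The first term is $o(\pi_d)$. So is the part of the sum with $w>(1+\eta)d$, since there $A_w\pi_w\leq2^{o(w)}Z^w$.

For the lower bound, send the zero word. Let $S$ be the set of nonzero words of weight at most $(1+\eta)d$, so $|S|=2^{o(d)}$. For $a\in S$, let $B_a$ be the event $\prod_{i:a_i=1}\Lambda_i\geq1$. On $B_a$ the decoder fails if the inequality is strict, and it fails with probability at least $1/2$ otherwise. Therefore
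$$
P_e(C)\geq\sum_{d\leq w\leq(1+\eta)d}A_w\pi_w-\sum_{a\neq b\in S}\Pr[B_a\cap B_b].
$$
As $\Lambda$ is not constant, $\E\Lambda^{1/4}=\gamma\sqrt Z$ with $\gamma<1$. Suppose that the supports of $a$ and $b$ have intersection of size $e$ and symmetric difference of size $e'$. Then $e'\geq d$ and $2e+e'\geq2d$. Markov's inequality, applied to the fourth root of the product of both likelihood ratios, gives
$$
\Pr[B_a\cap B_b]\leq Z^e(\gamma\sqrt Z)^{e'}\leq(\gamma Z)^d.
$$
So the subtracted sum is $o(\pi_d)$.
\end{proof}

\section{Codewords of low weight}\label{sec:5}

\subsection{The family $\RM_0(r,m)$}

The words of minimum weight of $RM(r,\mu)$ are the indicators $1_F$ of the flats of codimension $r$ \cite{Mac}. Every other nonzero word is at least $3/2$ times as heavy \cite{KT}. Let $\cM(r,m)$ be the set of words of weight $d$ in $\RM_0(r,m)$, and let $M(r,m)$ be its size.

\begin{lemm}\label{lemm:min}
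Let $1\leq r<m$. The nonzero words of $\RM_0(r,m)$ of weight less than $3d/2$ are
\begin{description}
\item[(i)] $2\cdot1_F$, where $F$ is a flat of codimension $r$;
\item[(ii)] $(1+2\ell)1_F$, where $F$ is a flat of codimension $r-1$ and $\ell$ is an affine Boolean function on $F$.
\end{description}
All of them have weight $d$, and $M(r,m)=2^r\gauss mr$, as for $RM(r,m)$.
\end{lemm}

\begin{proof}
The listed words belong to the code by Lemma~\ref{lemm:affine}. Conversely, let $0<\wl(f)<3d/2$. If $f=2g$, then $g\in RM(r,m-1)$ and we are in case (i).

Otherwise $f$ modulo $2$ is a word of minimum weight $d$ in $RM(r-1,m-1)$. After an affine change, $f=x_1\cdots x_{r-1}+2g$ with $g\in RM(r,m-1)$. On each hyperplane $x_i=0$, $i<r$, the weight of $g$ is less than $d/4=2^{m-2-r}$, so $g$ vanishes there. Hence $g=x_1\cdots x_{r-1}\ell$, which is case (ii).

The number of words is $2^r\gauss{m-1}{r}+2^m\gauss{m-1}{r-1}=2^r\gauss mr$.
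\end{proof}

\begin{lemm}\label{lemm:ext}
Let $2\leq r\leq m-2$, and split $f\in\cM(r,m)$ as $(f_0|f_1)$ according to one variable.
\begin{description}
\item[(a)] If $f_0\neq f_1$, then $f_1-f_0\in\cM(r-1,m-1)$. Each word of that set arises from exactly $2^{m-r+1}$ words $f$.
\item[(b)] If both halves are nonzero, then $f_0\in\cM(r,m-1)$ and $f_1(y)=\pm f_0(y+a)$ for some fixed $a$ and sign. Each $f_0\in\cM(r,m-1)$ arises from exactly $2^r$ such words $f$.
\end{description}
\end{lemm}

\begin{proof}
For (a), let $h\in\cM(r-1,m-1)$ have support $F$, and let $\ell$ run over the affine Boolean functions on $F$. If $h$ is of the form (i), take $f_0=(c+2\ell)1_F$ with $c\in\{0,1\}$. If it is of the form (ii), take $f_0=-h\,1_{\{\ell=1\}}$. Either way we get $2^{m-r+1}$ words $(f_0|f_0+h)$ of $\cM(r,m)$. There are also $M(r,m-1)$ words with equal halves. The identity
$$
M(r,m)=M(r,m-1)+2^{m-r+1}M(r-1,m-1)
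$$
shows that there are no others.

For (b), each $f_0\in\cM(r,m-1)$ gives at least $2^r$ different functions $\pm f_0(y+a)$, and the resulting words have the form (i) or (ii). There are also $2M(r-1,m-1)$ words with a zero half. The identity $M(r,m)=2M(r-1,m-1)+2^rM(r,m-1)$ completes the proof.
\end{proof}

\subsection{The codewords outside $\RM_0(r,m)$}

Let $f\in\cP(r)$, and divide the variables into $t=(t_1,\dots,t_\rho)$ and $z$. Put
$$
g(t,z)=(-1)^{\rho-t_1-\dots-t_\rho}f(t,z),\qquad
Q_J(z)=\sum_{t:\ t_j=0\text{ for all }j\in J}g(t,z).
$$
Up to the sign $(-1)^{|J|}$, the function $Q_J$ is the coefficient of $\prod_{j\notin J}t_j$ in $f$. Hence $Q_J\in\cP(r-\rho+|J|)$. Write $\lambda=Q_\emptyset$ and $Q_j=Q_{\{j\}}$.

The {\it fibre} $g(\cdot,z)$ has weight at least $\wl(\lambda(z))$, and we call it {\it tight} in case of equality. With $\delta_a$ the indicator of a point, a tight fibre is
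\begin{equation}\label{eq:tight}
0\ \text{ if }\lambda=0,\qquad \lambda\delta_a\ \text{ if }\lambda=\pm1,\qquad
\pm(\delta_a+\delta_{a'})\ \text{ if }\lambda=2,
\end{equation}
where $a=a'$ is allowed. The values $\lambda(z)$ and $Q_j(z)$ determine a tight fibre, except possibly when $\lambda(z)=2$ and $a\neq a'$. When $\lambda(z)=2$, we have $a_j\neq a'_j$ exactly if $Q_j(z)$ is odd.

\begin{lemm}\label{lemm:free}
The code $\cP(r,\mu)$ over $\Z_4$ has $2^{O(\mu\log\mu)}$ words of Lee weight at most $2^{\mu-r}$.
\end{lemm}

\begin{proof}
For a nonzero word, take as $t$ the variables of a monomial of highest degree. Then $\lambda$ is a nonzero constant. The weight bound forces $\rho=r$, $\lambda=\pm1$, and all fibres to be tight. Each $Q_j\in\cP(1)$ takes its values in $\{0,\lambda\}$, so it involves at most one variable. This leaves $O(\mu)$ choices for each $Q_j$, and these determine the word.
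\end{proof}

\begin{prop}\label{prop:odd}
Let $\eta=2^{-12}$ and $2\leq r\leq m-2$. The number of words of $\RM_s(r,m)\setminus\RM_0(r,m)$ of weight at most $(1+\eta)d$ is $2^{O(m\log m)}$, uniformly in $r$ and $s$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:poly}, such a word $f$ contains, with odd coefficient, a basic product of degree $r$ and type $\xi$. Let $(u,v)$ be the first block in which this product has degree one, and let $ut_1\cdots t_{r-1}$ be its reduction modulo $2$. Every basic product in $f$ that contributes to $ut_1\cdots t_{r-1}$ or to $vt_1\cdots t_{r-1}$ has the same first block of degree one, so it has the factor $u+2v$. Thus, with $\rho=r-1$ and $z=(u,v,y)$,
$$
\lambda=\pm(u+2v)+\alpha(y),\qquad\alpha\in\cP(1).
$$
There are $2^{O(m)}$ choices for the division of the variables and for $\lambda$. We fix them.

There are $d$ fibres and $d/4$ values of $y$. For each $y$, the function $\lambda$ takes all four values. Hence $\sum_z\wl(\lambda(z))=d$. Call $y$ {\it good} if its four fibres are tight. At most $\eta d$ values of $y$, a fraction $4\eta$, are not good.

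\medskip
{\it Step 1: each $Q_j$ has $m^{O(1)}$ possibilities.} Write
$$
Q_j=A(y)+uB(y)+vC(y)+e\,uv,
$$
with $A\in\cP(2)$, $B,C\in\cP(1)$ and $e$ constant. Consider the map
$$
\Phi(y)=(\alpha(y),B(y),C(y))=\Phi(0)+\sum_iy_i\varphi_i\in\Z_4^3.
$$
Each nonempty level set of $\Phi$ has density at least $2^{-9}>4\eta$, so it contains a good $y$. Let $K$ be the group generated by the vectors that occur at least three times among the $\varphi_i$. The image of $\Phi$ is invariant under translation by $K$.

We claim that the first coordinate is injective on $K$. Otherwise $K$ has a nonzero element $(0,b,c)$ with $2b=2c=0$. Choose good $y,y'$ with $\Phi(y)-\Phi(y')=(0,b,c)$. Then $\lambda(\cdot,\cdot,y)=\lambda(\cdot,\cdot,y')$, and
$$
Q_j(u,v,y)-Q_j(u,v,y')=\text{constant}+bu+cv.
$$
By (\ref{eq:tight}), this difference vanishes at the point where $\lambda=0$, so all its values are even. At the two points where $\lambda$ is odd it lies in $\{0,\pm1\}$, so it vanishes there too. A polynomial of degree at most one with three zeros in $\{0,1\}^2$ is zero. This contradiction proves the claim.

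So $K$ and $\alpha$ determine all but at most $128$ of the $\varphi_i$, which leaves $m^{O(1)}$ choices for $B,C,e$. These determine $A(y)$ for good $y$, since $Q_j$ vanishes at the point where $\lambda=0$. Two candidates for $A$ thus differ on a fraction at most $8\eta<1/4$ of the points, and so they are equal.

\medskip
{\it Step 2: the fibres with $\lambda=2$.} Fix all the $Q_j$, and put
$$
E_j=\{z:\lambda(z)=2,\ Q_j(z)\text{ is odd}\}.
$$
If every $E_j$ is empty, all tight fibres are determined. Otherwise fix $i$ with $E_i\neq\emptyset$. The indicator of $E_i$ has degree at most $5$, so $|E_i|\geq d/32$. On a tight fibre over $E_i$, the sign in (\ref{eq:tight}) is $Q_i(z)$. Name the two points so that $a_i=0$. For $j\neq i$, the value $Q_{\{i,j\}}(z)$ is $Q_i(z)$ if $a_j=0$ and is $0$ otherwise. So these values determine the fibre. On tight fibres outside $E_i$, they are already determined by $\lambda,Q_i,Q_j$.

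Let $e_j(y)\in\cP(1)$ be the coefficient of $uv$ in $Q_{\{i,j\}}$. It is an alternating sum of the four values of $Q_{\{i,j\}}$ at $y$. Take two candidate words $f,f'$ and a $y$ that is good for both. Then $e_j(y)-e'_j(y)$ equals $\pm(Q_{\{i,j\}}-Q'_{\{i,j\}})$ at the point where $\lambda=2$, and it lies in $\{0,\pm1\}$. Nonempty level sets of $e_j-e'_j$ have density at least $1/8>8\eta$, so this function never takes the value $2$. Therefore at most two of its variables have odd coefficients.

It follows that $e_j$ has $O(m^2)$ possibilities modulo $2$. Moreover, if $e_j\equiv e'_j\pmod 2$, then $Q_{\{i,j\}}=Q'_{\{i,j\}}$ at every $y$ that is good for both words.

\medskip
{\it Step 3: these data determine $f$.} Let $f,f'$ have the same $Q_j$ and, if some $E_j$ is nonempty, the same $e_j$ modulo $2$. They can differ only over the at most $2\eta d$ values of $y$ that are not good for both, and on at most $d/4-d/32$ further fibres, all with $\lambda=2$. On all these fibres together, each word has weight at most $8\eta d+7d/16+\eta d$. Their distance is thus at most $(7/8+18\eta)d<d$, so $f=f'$.

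The total number of choices is $2^{O(m)}m^{O(r)}$.
\end{proof}

\subsection{The number of codewords of minimum weight}

Put $\cT_s(r,m)=\RM_s(r,m)\cap\RM_0(r,m)$, and let $M_s(r,m)$ be its number of words of weight $d$.

\begin{prop}\label{prop:rec}
If $r=m/2+O(\sqrt m)$, then $M_s(r,m)\sim\theta_sM(r,m)$ uniformly in $s$, with $\theta_s$ as in (\ref{eq:theta}).
\end{prop}

\begin{proof}
The case $s=0$ is trivial. Let $s\geq1$, let $(u,v)$ be the first block, and write $f\in\cM(r,m)$ as
$$
f=f_\emptyset+uf_u+vf_v+uvf_{uv}.
$$
By Proposition~\ref{prop:poly}, $f\in\cT_s(r,m)$ if and only if no monomial of degree $r$ in $f$ has $v_i$ in its first block of degree one. This is equivalent to
$$
f_\emptyset\in\cT_{s-1}(r,m-2),\quad f_v\in\cP(r-2,m-3),\quad f_{uv}\in\cT_{s-1}(r-2,m-2).
$$
Call $f$ {\it one-sided} if it vanishes on $u=0$ or on $u=1$. There are four cases.

\begin{enumerate}
\item The word is one-sided and independent of $v$. The conditions hold, and there are $2M(r-1,m-2)$ such words.
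\item The word is one-sided and depends on $v$. Its nonzero half lies in $\cM(r-1,m-1)$, and only the condition on $f_{uv}$ remains. Lemma~\ref{lemm:ext}(a) gives $2^{m-r+2}M_{s-1}(r-2,m-2)$ words.
\item The word is not one-sided and is independent of $v$. It comes from $\cM(r,m-1)$, and only the condition on $f_\emptyset$ remains. Lemma~\ref{lemm:ext}(b) gives $2^rM_{s-1}(r,m-2)$ words.
\item The word is not one-sided and depends on $v$. By Lemma~\ref{lemm:ext}(b), its half $u=0$ has weight $d/2$ and also depends on $v$. So $f_v$ is a nonzero word of $\cP(r-2,m-3)$ of weight at most $d/2$. Lemma~\ref{lemm:free} leaves $2^{O(m\log m)}$ choices for $f_v$, and by Lemma~\ref{lemm:ext} each arises from at most $2^m$ words.
\end{enumerate}

We have $M(r,m)\sim c_0\,2^{r(m-r+1)}$, where $c_0=\prod_{i\geq1}(1-2^{-i})^{-1}$. So the fourth case is negligible compared with the first. The ratio $\vartheta_s(r,m)=M_s(r,m)/M(r,m)$ therefore satisfies
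$$
\vartheta_s(r,m)\sim\frac2n+\frac1d\,\vartheta_{s-1}(r-2,m-2)+\frac dn\,\vartheta_{s-1}(r,m-2).
$$
Since $\vartheta_0=1$ and $d=n^{1/2+o(1)}$, we get $\vartheta_1\sim\theta_1$, and then
$$
\vartheta_2\sim\frac2n+\frac1d\Big(\frac1d+\frac{4d}n\Big)+\frac dn\Big(\frac4d+\frac dn\Big)=\theta_2.
$$
For $s\geq3$, the description by monomials gives $\vartheta_{s-1}\leq\vartheta_2=n^{-1+o(1)}$. Hence $\vartheta_s\sim2/n$.
\end{proof}

The results of the paper on the families $\RM_s(r,m)$ are collected in the following theorem.

\begin{theo}\label{theo:main}
Let $W$ be a BMS channel with $0<I(W)<1$. Let $m\to\infty$ and $R(r,m)\to R\in(0,I(W))$. Put $n=2^m$ and $d=2^{m-r}$, and let $\theta_s$ be given by (\ref{eq:theta}). Then, uniformly for $0\leq s\leq\lfloor\frac{m-1}2\rfloor$:
\begin{enumerate}
\item the code $\RM_s(r,m)$ has $(1+o(1))\,\theta_s\,2^r\gauss mr$ words of minimum weight;
\item its block error probability is
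$$
P_e(\RM_s(r,m))\sim\theta_s\,2^r\gauss mr\,\pi_d=\exp(-n^{1/2+o(1)});
$$
\item $P_e(\RM_s(r,m))\sim\theta_s\,P_e(RM(r,m))$.
\end{enumerate}
\end{theo}

\begin{proof}
Take $\eta=2^{-12}$. By Lemma~\ref{lemm:min} and Proposition~\ref{prop:odd}, the nonzero words of weight at most $(1+\eta)d$ are the $M_s(r,m)$ words of Proposition~\ref{prop:rec} and $2^{O(m\log m)}$ others. The latter are negligible, because $M_s(r,m)=2^{m^2/4+o(m^2)}$ and $\pi_w\leq\pi_d$ for $w\geq d$. This proves the first claim and, with Theorem~\ref{theo:union}, the second. In the same range of weights $RM(r,m)$ has only its $2^r\gauss mr$ words of minimum weight, so Theorem~\ref{theo:union} also gives the third.
\end{proof}

\section{Conclusion}\label{sec:6}

All the $\Z_4$-linear Reed-Muller families of \cite{PRS} achieve capacity on every BMS channel. For $s\geq1$, at constant rate and large length, their weight distribution differs from that of $RM(r,m)$ already at the minimum weight. This makes them more reliable at every positive rate below capacity. The gain is polynomial in the length, while $\log P_e$ is asymptotic to $d\log Z$ for all these codes.

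The results concern maximum likelihood decoding, and we give no efficient decoder. The full weight distribution also remains to be found. Finally, our proof uses the inclusion in the affine-invariant code $\RM_0(r+1,m)$. It would be interesting to know whether every quaternary linear code whose residue and torsion codes both equal $RM(r,\mu)$ achieves capacity on all BMS channels.

\end{document}
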